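# Classification of the von Neumann algebras of Baumslag–Solitar groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two nonamenable icc Baumslag–Solitar groups $\mathrm{BS}(m,n)$ and $\mathrm{BS}(p,q)$ have isomorphic II$_1$ factors if and only if $|m/n|=|p/q|^{\pm1}$. This completes the partial classification of Meesschaert and Vaes, and shows that the set of scales computed by Elder and Willis is a complete invariant of the factor. More generally, for every nonamenable, nonunimodular icc group acting cocompactly on a locally finite tree with abelian stabilizers, we show that an explicit nonsingular equivalence relation is a complete invariant of the group factor. All these factors have fundamental group $\mathbb R_{>0}$.

## 1. Introduction

### Known results

Let $\mathrm{BS}(m,n)=\langle a,t\mid ta^mt^{-1}=a^n\rangle$. This group is nonamenable and icc exactly when $|m|,|n|\ge2$ and $|m|\ne|n|$. Elder and Willis [EW] studied its closure $G_{m,n}$ in the automorphism group of the Bass–Serre tree. They showed that the set of scales of $G_{m,n}$ is
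$$\{(|m|/d)^k,\ (|n|/d)^k : k\ge0\},\qquad d=\gcd(m,n).\tag{1}$$

The groups $G_{m,n}$ were classified in [HR]. The Baumslag–Solitar groups have been classified up to quasi-isometry (Farb–Mosher and Whyte [Wh]), up to commensurability [CKZ], and recently up to measure equivalence [GPTTW].

The classification of their von Neumann algebras has remained partial. In the nonamenable icc case, Fima [Fi] proved that $L(\mathrm{BS}(m,n))$ is prime and has no Cartan subalgebra. The best classification result is that of Meesschaert and Vaes [MV]: the number $|m/n|^{\pm1}$ is an invariant of the factor up to stable isomorphism. To my knowledge the converse was open, even for $\mathrm{BS}(2,3)$ and $\mathrm{BS}(4,6)$.

### New results

**Theorem A.** *For nonamenable icc groups $\mathrm{BS}(m,n)$ and $\mathrm{BS}(p,q)$, the following are equivalent.*

1. *$L(\mathrm{BS}(m,n))\cong L(\mathrm{BS}(p,q))$.*
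2. *$|m/n|=|p/q|^{\pm1}$.*
3. *$G_{m,n}$ and $G_{p,q}$ have the same set of scales.*

*Moreover, these factors have fundamental group $\mathbb R_{>0}$.*

For example, the pairwise incommensurable groups $\mathrm{BS}(2k,3k)$, $k\geq1$, all have the same factor.

Theorem A is a case of a general classification. An *abelian graph of groups* $\mathcal G$ is a finite connected graph of countable abelian groups in which each edge group has finite index in the adjacent vertex groups. It is *reduced* if only loops have an end of index $1$. This can always be arranged by collapsing edges. Let $\Gamma$ be the fundamental group. We attach two objects to $\mathcal G$.

* The group $\Delta_\Gamma\le\mathbb Q_{>0}$ consists of the products $\prod m_i/n_i$ over closed paths, where $m_i,n_i$ are the indices at the two ends of the $i$-th edge. It is the image of the modular function of the closure of $\Gamma$ in the automorphism group of the tree. We call $\Gamma$ *nonunimodular* if $\Delta_\Gamma\ne\{1\}$.
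* The *dual relation* $\mathcal R_{\mathcal G}$ lives on the disjoint union $\bigsqcup_v\widehat{\Gamma_v}$ of the duals of the vertex groups, with Haar measure. It is generated by declaring characters at the two ends of an edge equivalent when they induce the same character of the edge group.

If all the groups are $\mathbb Z^d$, then $\Gamma$ is a *generalized Baumslag–Solitar (GBS) group of rank $d$*. Conjugation on finite index subgroups of a vertex group then defines the *holonomy* $h:\Gamma\to \mathrm{GL}_d(\mathbb Q)$, and $\Delta_\Gamma=|\det h(\Gamma)|$. We always present GBS groups by reduced graphs.

**Theorem B.** *Let $\Gamma,\Gamma'$ be nonamenable, nonunimodular GBS groups of rank one. Then $L(\Gamma)\cong L(\Gamma')$ if and only if $\Delta_\Gamma$ and $\Delta_{\Gamma'}$ have the same closure in $\mathbb R_{>0}$. The same holds in arbitrary, possibly different, ranks, provided both groups act faithfully on their trees and have amenable holonomy groups.*

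So these groups give one factor for each rational $\lambda\in(0,1)$, and one more factor shared by all those with noncyclic $\Delta_\Gamma$.

In Section 3 we associate a tracial von Neumann algebra $\Phi(\mathcal R)$ to every nonsingular countable equivalence relation $\mathcal R$ on a standard probability space. Two ergodic relations are *stably isomorphic* if they have isomorphic restrictions to non-null sets.

**Theorem C.** *The algebra $\Phi(\mathcal R)$ is a factor if and only if $\mathcal R$ is ergodic. In that case it is a II$_1$ factor with fundamental group $\mathbb R_{>0}$. For ergodic $\mathcal R,\mathcal R'$, we have $\Phi(\mathcal R)\cong\Phi(\mathcal R')$ if and only if $\mathcal R$ and $\mathcal R'$ are stably isomorphic.*

**Theorem D.** *Let $\mathcal G$ be a reduced abelian graph of groups whose fundamental group $\Gamma$ is nonamenable and nonunimodular. Then $\Gamma$ is icc if and only if $\mathcal R_{\mathcal G}$ is ergodic, and in that case $L(\Gamma)\cong\Phi(\mathcal R_{\mathcal G})$. Hence the stable isomorphism class of $\mathcal R_{\mathcal G}$ is a complete invariant of $L(\Gamma)$.*

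When the action on the tree is not faithful, finer dynamical invariants appear.

**Corollary E.** *Let $2\le m<n$, and let $S\in\mathrm{GL}_d(\mathbb Z)$ have no root of unity as an eigenvalue. Form $\mathbb Z^d\rtimes\mathrm{BS}(m,n)$, with $a$ acting trivially and $t$ acting by $S$. The factors of these groups are completely classified by the ratio $n/m$ and the entropy of the toral automorphism $S$.*

None of these results uses the recently announced isomorphism of the free group factors [OAI]. We use that result only in Section 6, to treat the unimodular GBS groups of rank one, which are not icc.

### The idea

We write a matrix algebra over $L(\mathrm{BS}(m,n))$ as the algebra obtained from a subalgebra $N$ by freely adjoining operator-valued circular elements. Such an extension depends only on an $N$-bimodule $H$. The defining relation of the group forces an isomorphism between two different finite multiples of $H$, in the ratio $|m|:|n|$. Hence $H$ is isomorphic to its own infinite multiple. The extension therefore contains infinitely many free generators, and these absorb all information except the dual relation.

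Analogous type III phenomena are Shlyakhtenko's free absorption for free Araki–Woods factors and the edge sliding in [GPTTW]. The rigidity half of Theorem C follows the strategy of [MV].

## 2. Tools

All von Neumann algebras have separable predual and a faithful normal tracial state. Inclusions and amalgamated free products respect the traces. We write $M\cong_AM'$ for a trace-preserving isomorphism that is the identity on $A$. For $A\subset N$ and an $A$-bimodule $H$, put
$$\operatorname{Ind}_A^NH=L^2(N)\otimes_AH\otimes_AL^2(N).$$

The direct sum of $j\le\infty$ copies of $H$ is $H^j$. We write $H\ll K$ if $H$ embeds in $K^\infty$. In that case $H^\infty\oplus K^\infty\cong K^\infty$. In particular, $H\ll K\ll H$ implies $H^\infty\cong K^\infty$.

### 2.1 Circular extensions

We use Shlyakhtenko's construction [Sh], as presented in [KV, §3]. Given an $N$-bimodule $H$, let $\tilde H=H\oplus\overline H$, with the antiunitary flip $J$. The Fock space is
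$$\mathcal F_N(\tilde H)=L^2(N)\oplus\bigoplus_{j\ge1}\tilde H^{\otimes_N j}.$$
For left and right bounded $\xi\in\tilde H$, let $\ell(\xi)$ be the creation operator and put $W(\xi)=\ell(\xi)+\ell(J\xi)^*$. Let $\mathcal C(N,H)$ be the von Neumann algebra generated by $N$ and all $W(\xi)$.

The vacuum $1\in L^2(N)$ is a cyclic and separating trace vector. Thus a von Neumann subalgebra for which the vacuum is cyclic is all of $\mathcal C(N,H)$. The Wick words
$$\sum_{i=0}^j\ell(\xi_1)\cdots\ell(\xi_i)\,\ell(J\xi_{i+1})^*\cdots\ell(J\xi_j)^*\qquad(j\ge1)$$
span a dense subspace of $\mathcal C(N,H)\ominus N$.

**Lemma 2.1.**

* (a) *If $H\cong K$, then $\mathcal C(N,H)\cong_N\mathcal C(N,K)$.*
* (b) *$\mathcal C(N,H\oplus K)\cong_N\mathcal C(N,H)*_N\mathcal C(N,K)$.*
* (c) *If $A\subset N$, then $N*_A\mathcal C(A,H)\cong_N\mathcal C(N,\operatorname{Ind}_A^NH)$.*
* (d) *$\mathcal C(B\,\bar\otimes\, P,L^2(B)\otimes H)=B\,\bar\otimes\,\mathcal C(P,H)$, and $\mathcal C$ respects direct sums of pairs $(N,H)$.*
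* (e) *If a projection $p\in N$ has central support $1$, then $p\,\mathcal C(N,H)\,p\cong\mathcal C(pNp,pHp)$.*
* (f) *$\mathcal C(\mathbb C,\mathbb C^j)=L(\mathbb F_{2j})$ for $1\le j\le\infty$.*

*Proof.* Parts (a) and (d) follow from the definition. Part (b) is [Sh, Proposition 2.17], and (f) is Voiculescu's free Gaussian functor.

For (c), view $\tilde H$ as $1\otimes\tilde H\otimes1\subset\operatorname{Ind}_A^N\tilde H$. The algebra generated by $A$ and the $W(\xi)$, $\xi\in\tilde H$, preserves $\mathcal F_A(\tilde H)$ and is a copy of $\mathcal C(A,H)$. Together with $N$ it has the vacuum as a cyclic vector. For $x\in N\ominus A$ and bounded $\xi,\eta\in\tilde H$ we have
$$\ell(\xi)^*x\,\ell(\eta)=\langle\xi,E_A(x)\eta\rangle_A=0.$$
So when an alternating product of Wick words in $\tilde H$ and elements of $N\ominus A$ is applied to the vacuum, only the pure creation terms survive. The resulting vector is orthogonal to $L^2(A)$. This is freeness over $A$.

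For (e), full central support gives $K\otimes_NK'=Kp\otimes_{pNp}pK'$ for all bimodules $K,K'$. Hence $p\mathcal F_N(\tilde H)p=\mathcal F_{pNp}(p\tilde Hp)$. So $pNp$ and the $W(\xi)$, $\xi\in p\tilde Hp$, generate a copy of $\mathcal C(pNp,pHp)$ for which the trace vector of the corner is cyclic. ∎

### 2.2 Interpolated free group factors

Let $R$ be the hyperfinite II$_1$ factor. Let $\mathcal K_s$ be the $R\,\bar\otimes\,R^{\rm op}$-module of dimension $s\in(0,\infty]$, viewed as an $R$-bimodule. We give $\mathbb C^m$ the uniform trace. We use the following known facts.

**(F1)** For $0<s\le1$, we have $\mathcal C(R,\mathcal K_s)\cong L(\mathbb F_{1+2s})$.

Indeed, $\mathcal K_s=L^2(R)p\otimes pL^2(R)$ for a projection with $\tau(p)^2=s$. So $\mathcal C(R,\mathcal K_s)=W^*(R,px_1p,px_2p)$, where $x_1,x_2$ is a semicircular family free from $R$. This is Dykema's definition of $L(\mathbb F_{1+2s})$ [D2].

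**(F2)** If $m,n\ge2$ and $(m,n)\ne(2,2)$, then $\mathbb C^m*\mathbb C^n\cong L(\mathbb F_{2-1/m-1/n})$ [D1]. By the amplification formula [D2, Ra] and (F1),
$$M_2(\mathbb C^m*\mathbb C^n)\cong\mathcal C(R,\mathcal K_s),\qquad s=\tfrac18\left(1-\tfrac1m-\tfrac1n\right).$$

**(F3)** If $P$ is hyperfinite (not necessarily a factor) or an interpolated free group factor, then $P*L(\mathbb F_\infty)\cong L(\mathbb F_\infty)$ [D1, D2].

**(F4)** If almost all fibres of a direct integral over $X$ are isomorphic to one II$_1$ factor $P$, then the integral is isomorphic over $L^\infty(X)$ to $L^\infty(X)\,\bar\otimes\,P$ [Ta, §IV.8].

### 2.3 Two lemmas on bimodules

Call $N$-bimodules $H$ and $K$ *commensurable* if $H^a\cong K^b$ for some positive integers $a,b$. This is an equivalence relation.

**Lemma 2.2.** *Suppose $K^a\cong K^b$ for distinct positive integers $a,b$. Then every bimodule commensurable with $K$ is isomorphic to $K^\infty$.*

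*Proof.* If $H^c\cong K^d$, then $H^{ca}\cong H^{cb}$. Hence the von Neumann algebra of bimodule endomorphisms of $H$ has no nonzero finite direct summand. Its unit is therefore a sum of infinitely many projections equivalent to $1$. So $H\cong H^\infty\cong K^\infty$. ∎

For an abelian subalgebra $B\subset N$ with unit $q$, define the $N$-bimodule
$$K(B)=L^2(N)q\otimes_BqL^2(N).$$

**Lemma 2.3.** *Suppose $q=q_1+\dots+q_j$, where the $q_i$ are mutually equivalent projections of $B'\cap qNq$. Then*
$$K(B)\cong K(Bq_1)^{j^2}\cong K\Big(\bigoplus_iBq_i\Big)^{j}.$$

*Proof.* The $N$-$B$-bimodules $L^2(N)q_i$ are mutually isomorphic, and $b\mapsto bq_i$ is an isomorphism $B\to Bq_i$. So each of the $j^2$ summands $L^2(N)q_i\otimes_Bq_{i'}L^2(N)$ of $K(B)$ is isomorphic to $K(Bq_1)$. On the other hand, $K(\bigoplus_i Bq_i)=\bigoplus_iK(Bq_i)$ has $j$ such summands. ∎

## 3. Proof of Theorem C

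Let $\mathcal R$ be a nonsingular countable equivalence relation on $(X,\mu)$, and let $A=L^\infty(X,\mu)$. The space $L^2(\mathcal R)$ is an $A$-bimodule via $(a\xi b)(x,y)=a(x)\xi(x,y)b(y)$.

Partitioning $\mathcal R$ into graphs of partial automorphisms $\varphi$ decomposes $L^2(\mathcal R)$ into bimodules $H(\varphi)$. Relative tensor products and conjugates of these correspond to composition and inversion. The diagonal gives $L^2(A)\subset L^2(\mathcal R)$. Define
$$\Phi(\mathcal R)=\mathcal C\big(A,L^2(\mathcal R)^\infty\big).$$
A priori this depends on $\mu$, and not only on its class. By Lemma 2.1,
$$\Phi(\mathcal R)\cong_A\big(A\,\bar\otimes\,L(\mathbb F_\infty)\big)*_A\Phi(\mathcal R)\cong_A\Phi(\mathcal R)*_A\Phi(\mathcal R).\tag{2}$$

We need two results about $M=M_1*_AM_2$. Here $\prec$ is Popa's intertwining relation.

**(I1)** If $Q\subset qM_1q$ and $Q\not\prec_{M_1}A$, then the quasi-normalizer of $Q$ in $qMq$ lies in $M_1$ ([IPP]; see [CH, Theorem 2.4]).

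**(I2)** If $A$ is amenable and $Q\subset M$ is a nonamenable subfactor, then $Q'\cap M\prec_MM_i$ for some $i$ [CH, Theorem 1.1].

### Factoriality

Let $Q=1\otimes L(\mathbb F_\infty)$ in the first decomposition in (2). Since $Q$ is diffuse, $Q\not\prec A$ inside $A\,\bar\otimes\, Q$. So (I1) gives
$$Q'\cap\Phi(\mathcal R)=A.\tag{3}$$
In particular, the centre lies in $A$. An element $a\in A$ is central if and only if $a\xi=\xi a$ for all $\xi\in L^2(\mathcal R)$, that is, if and only if $a$ is $\mathcal R$-invariant.

### Fundamental group

**Lemma 3.1.** *If $D$ is hyperfinite and contains $A$ in its centre, then*
$$\mathcal C\big(D,\operatorname{Ind}_A^DL^2(\mathcal R)^\infty\big)\cong_A\Phi(\mathcal R).$$

*Proof.* By Lemma 2.1(c), the left side is $D*_A\Phi(\mathcal R)$. Write $D=\int_X^\oplus D_x\,d\mu$. By (F3) and (F4),
$$D*_A\big(A\,\bar\otimes\,L(\mathbb F_\infty)\big)=\int_X^\oplus D_x*L(\mathbb F_\infty)\,d\mu\ \cong_A\ A\,\bar\otimes\,L(\mathbb F_\infty).$$
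Now use (2). ∎

Taking $D=A\,\bar\otimes\,R$ gives $\Phi(\mathcal R)\cong\mathcal C(A\,\bar\otimes\,R,\ L^2(\mathcal R)\otimes\mathcal K_\infty)$. For every nonzero projection $p\in R$, the pair $(pRp,p\mathcal K_\infty p)$ is isomorphic to $(R,\mathcal K_\infty)$. By Lemma 2.1(e), the corner cut by $1\otimes p$ is isomorphic to $\Phi(\mathcal R)$. So for ergodic $\mathcal R$ the fundamental group is $\mathbb R_{>0}$.

### Stably isomorphic relations give isomorphic factors

Let $\mathcal R$ on $(X,\mu)$ and $\mathcal R'$ on $(X',\mu')$ be ergodic and stably isomorphic. They are the restrictions of one ergodic nonsingular countable relation $\mathcal T$ on $X\sqcup X'$. Cover $\mathcal T\cap(X\times X')$ by the graphs of nonsingular injections $\varphi_i:U_i\to X'$, $i\ge1$.

We couple $\mu$ and $\mu'$ along $\mathcal T$, as in Thorisson's shift-coupling. Put $\rho_0=\mu$ and $\rho'_0=\mu'$, and define
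$$\nu_i=\min\big(\rho_{i-1}|_{U_i},\ \varphi_i^*\rho'_{i-1}\big),\qquad\rho_i=\rho_{i-1}-\nu_i,\qquad\rho_i'=\rho_{i-1}'-(\varphi_i)_*\nu_i .$$
The decreasing limits $\rho\le\mu$ and $\rho'\le\mu'$ have equal mass, and $\rho|_{U_i}\perp\varphi_i^*\rho'$ for every $i$. If they were nonzero, ergodicity would give some $\varphi_i$ mapping a non-null part of $\{d\rho/d\mu>0\}$ into $\{d\rho'/d\mu'>0\}$. This contradicts the singularity. Hence
$$\sum_i\nu_i=\mu,\qquad\sum_i(\varphi_i)_*\nu_i=\mu'.$$

Shrink $U_i$ to $\{d\nu_i/d\mu>0\}$ and let $(Y,\nu)=\bigsqcup_i(U_i,\nu_i)$. The inclusions define a measure-preserving map $Y\to X$, and the $\varphi_i$ define one $Y\to X'$. The relations $\mathcal R$ and $\mathcal R'$ pull back to the same nonsingular countable relation $\mathcal S$ on $Y$. With $D=L^\infty(Y,\nu)\supset A$, we have
$$\operatorname{Ind}_A^DL^2(\mathcal R)\cong\bigoplus_{i,j}1_{U_i}L^2(\mathcal R)1_{U_j}\cong L^2(\mathcal S).$$
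Lemma 3.1 gives $\Phi(\mathcal S)\cong\Phi(\mathcal R)$. By symmetry, $\Phi(\mathcal S)\cong\Phi(\mathcal R')$.

### The factor determines the relation

For an abelian $A\subset M$ with $\mathcal Z(A'\cap M)=A$, Meesschaert and Vaes define a relation $\mathcal R(A\subset M)$. Its full pseudogroup consists of those $\varphi$ for which $H(\varphi)$ embeds in $L^2(M)$ [MV, Lemma 2.4 and Proposition 3.1]. If two such subalgebras $A,B$ of a II$_1$ factor are quasi-regular and satisfy $A\prec B$ and $B\prec A$, then their relations are stably isomorphic [MV, Theorem 3.3].

Let $M=\Phi(\mathcal R)$. By (3), $\mathcal Z(A'\cap M)=A$. The Fock space is isomorphic to $L^2(\mathcal R)^\infty$ as an $A$-bimodule, so $\mathcal R(A\subset M)=\mathcal R$.

The elements $w\in M$ with $Aw=wA$ are closed under products and adjoints. They include $A$, and $W(\xi)$ for bounded $\xi$ in any single summand $H(\varphi)$. So they span a weakly dense subalgebra, and $A$ is quasi-regular.

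Suppose now that $M$ is a factor and also equals $\Phi(\mathcal R')$, with canonical abelian subalgebra $B$. By symmetry, it suffices to prove $B\prec_MA$. Assume this fails.

Use (2) to write $M=M_1*_AM_2$ with $M_i\cong\Phi(\mathcal R)$. By (3) applied to $\mathcal R'$, and (I2), we may assume $B\prec_MM_1$. So there are projections $p\in B$ and $q\in M_1$, a unital normal homomorphism $\theta:Bp\to qM_1q$, and a nonzero partial isometry $v\in pMq$ with $bv=v\theta(b)$ for $b\in Bp$.

Put $f=v^*v$. Cutting down $\theta$, we may assume that $q$ is the support of $E_{M_1}(f)$. Then $vy\ne0$ for every nonzero $y\in qM_1$. Composing intertwiners and using $B\not\prec_M A$, we get $\theta(Bp)\not\prec_{M_1}A$.

If $Bw=wB$, then $\theta(Bp)\,v^*wv=v^*wv\,\theta(Bp)$, so $v^*wv\in M_1$ by (I1). By density, $fMf=v^*Mv\subset M_1$. Since $M_1$ is a factor and $0\ne f\in M_1$, this forces $M=M_1$, which is false. Theorem C is proved. ∎

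## 4. Proof of Theorem D

### Step 1. Preparing the graph

Call an edge *plain* if its two indices are both $1$ or both at least $2$, and *ascending* otherwise. Call it *thick* if both indices are at least $2$ and they are not both $2$. Since $\mathcal G$ is reduced, every ascending edge is a loop.

If there is no ascending edge, nonunimodularity gives an edge $e_0$ with unequal indices. This edge is thick.

Otherwise, choose an ascending loop $e_1$ at a vertex $v_0$. It is given by an injection $\theta:\Gamma_{v_0}\to\Gamma_{v_0}$ whose image $\Lambda$ has index $c\ge2$. There is another edge $e_0$ at $v_0$, since otherwise $\Gamma$ would be metabelian. For each end of $e_0$ at $v_0$, replace the embedding $\iota:\Gamma_{e_0}\to\Gamma_{v_0}$ by $\theta^2\circ\iota$. This makes $e_0$ thick.

These replacements are slide moves, so they do not change $\Gamma$. They do not change the dual relation either. Indeed, $e_1$ gives $x\sim x\circ\theta$ for all $x\in\widehat{\Gamma_{v_0}}$, and $x\mapsto x\circ\theta$ is surjective.

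In both cases we now remove the loops. For each loop at a vertex $v$, add a vertex $v'$ with group $\Gamma_v$. Join it to $v$ by an edge whose two embeddings are the identity, and move one end of the loop to $v'$. For $e_1$, move the end of index $1$. The group is unchanged. The new dual relation $\mathcal R$ restricts to $\mathcal R_{\mathcal G}$ on a set meeting every class.

The graph now has no loops, its plain edges form a connected spanning subgraph, and $e_0$ is thick. Moreover, one of the following holds.

* **Case I.** All edges are plain.
* **Case II.** The edge $e_1$ has index $1$ at $v_0'$ and image $\Lambda$ of index $c\ge2$ at $v_0$. An edge with indices $(1,1)$ joins $v_0$ to $v_0'$. The edge $e_0$ has an end at $v_0$, with image $\Sigma\le\Lambda$.

For $\mathrm{BS}(m,n)$ we are in Case I, with two vertices and two edges, of indices $(1,1)$ and $(|m|,|n|)$.

### Step 2. A free product over the vertex algebras

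This step adapts Ueda's description of an HNN extension as a corner of an amalgamated free product [Ue].

Choose a maximal tree and an orientation. For an edge $e$ from $v$ to $w$, with embeddings $\iota_v,\iota_w$, let $t_e\in\Gamma$ be the stable letter. Thus $t_e\iota_w(g)t_e^{-1}=\iota_v(g)$, and $t_e=1$ on the tree. Let $k$ be the number of vertices and let $\varepsilon_{vw}$ be matrix units. Put
$$M=M_k(\mathbb C)\otimes L(\Gamma),\qquad A=\bigoplus_v\varepsilon_{vv}\otimes L(\Gamma_v),\qquad Q_e=W^*(A,\ \varepsilon_{vw}\otimes t_e).$$
Write $1_v=\varepsilon_{vv}\otimes1$ and $1_e=1_v+1_w$. Note that $A=L^\infty(\bigsqcup_v\widehat{\Gamma_v})$.

The $Q_e$ generate $M$. Each $Q_e$ is densely spanned by $A$ and the reduced words of positive length along paths using only $e$ and its reverse. A nonzero product of such words, in which consecutive words use different edges, is again reduced. By the normal form theorem [Se, §I.5.2], reduced words of positive length are orthogonal to $A$. Therefore
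$$M=\mathop{\ast}_{A}\,(Q_e)_e .\tag{4}$$

Let $e$ have indices $m$ at $v$ and $n$ at $w$. Let $B_e\subset A1_e$ be the diagonal copy of $L(\Gamma_e)$. A Borel section of $\widehat{\Gamma_v}\to\widehat{\Gamma_e}$ identifies $L(\Gamma_v)$ with $L(\Gamma_e)\otimes\mathbb C^m$, and similarly at $w$. Since $Q_e1_e\cong M_2(L(\Gamma_v*_{\Gamma_e}\Gamma_w))$, we obtain
$$Q_e=A(1-1_e)\oplus(B_e\,\bar\otimes\,P_e),\qquad A1_e=B_e\otimes D_e,\tag{5}$$
where
$$P_e=M_2(\mathbb C^m*\mathbb C^n)\ \supset\ D_e=\mathbb C^m\oplus\mathbb C^n .$$

In Case II we make the identification for $e_0$ at $v_0$ in two stages. With $j=[\Lambda:\Sigma]$, we take
$$L(\Lambda)=L(\Sigma)\otimes\mathbb C^j,\qquad L(\Gamma_{v_0})=L(\Lambda)\otimes\mathbb C^c=L(\Sigma)\otimes\mathbb C^j\otimes\mathbb C^c.\tag{6}$$

### Step 3. Writing $M$ as a circular extension

By (F2), $P_{e_0}\cong\mathcal C(R,\mathcal K_s)$ for a rational $s>0$. Since $P_{e_0}$ is a II$_1$ factor, we may conjugate by a unitary and assume $D_{e_0}\subset R$.

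Put $P^\circ_{e_0}=R$, and $P_e^\circ=P_e$ for $e\neq e_0$. Define $Q_e^\circ\subset Q_e$ by replacing $P_e$ with $P_e^\circ$ in (5), and let
$$N=\mathop{\ast}_{A}\,(Q^\circ_e)_e\subset M.$$
By Lemma 2.1(d), $Q_{e_0}=\mathcal C(Q_{e_0}^\circ,L^2(B_{e_0})\otimes\mathcal K_s)$, where $A(1-1_{e_0})$ acts as zero on the bimodule. By (4) and associativity, $M=N*_{Q^\circ_{e_0}}Q_{e_0}$. So Lemma 2.1(c) gives
$$M\cong_N\mathcal C(N,H),\qquad H=\operatorname{Ind}_{Q^\circ_{e_0}}^N\big(L^2(B_{e_0})\otimes\mathcal K_s\big).\tag{7}$$

### Step 4. The bimodule $H$ has infinite multiplicity

All bimodules $K(\cdot)$ are formed in $N$. Put $K_v=K(A1_v)$.

Replacing $\mathcal K_s$ by $\mathcal K_1$ in the formula for $H$ gives $K(B_{e_0})$. Since $s$ is rational, $H$ is commensurable with $K(B_{e_0})$.

Let $e$ be an edge with indices $m$ at $v$ and $n$ at $w$. The projections $1_v$ and $1_w$ are equivalent in $P_e^\circ$, which commutes with $B_e$. Lemma 2.3 gives
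$$K(B_e)\cong K(B_e1_v)^4\cong K(B_e1_w)^4.\tag{8}$$

If $e$ is plain, then the minimal projections of $\mathbb C^m$ are mutually equivalent in $P_e^\circ$, and so are those of $\mathbb C^n$. This is trivial for indices $(1,1)$. For thick edges it holds because $P_e^\circ$ is a factor. For indices $(2,2)$, the generating involutions of $\mathbb Z/2*\mathbb Z/2$ have infinite conjugacy classes, so their spectral projections have centre-valued trace $1/2$. Lemma 2.3 and (8) now give
$$K(B_e)\cong K_v^{4m}\cong K_w^{4n}\qquad\text{for plain }e.\tag{9}$$
If $e$ is ascending, with index $1$ at $v$, then (8) says $K(B_e)\cong K_v^4$.

The plain edges connect all vertices. Hence $H$, all the $K_v$ and all the $K(B_e)$ are commensurable. We claim that some $K_v$ satisfies the hypothesis of Lemma 2.2.

*Case I.* Choose a closed path at a vertex $v$ with $\prod m_i\ne\prod n_i$. Applying (9) along it gives $K_v^{\prod4m_i}\cong K_v^{\prod4n_i}$.

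*Case II.* In the notation of (6), consider $(\mathbb C^j)'\cap1_{v_0}R1_{v_0}$. This algebra commutes with $L(\Lambda)1_{v_0}$. It is a direct sum of $j$ factors of type II$_1$, and in each summand the $c$ minimal projections of $\mathbb C^c$ have equal trace. So these projections are equivalent in it. Lemma 2.3 gives $K(L(\Lambda)1_{v_0})\cong K_{v_0}^c$. Using (9) for the $(1,1)$-edge and (8) for $e_1$, we get
$$K_{v_0}^4\cong K_{v_0'}^4\cong K(B_{e_1})\cong K(L(\Lambda)1_{v_0})^4\cong K_{v_0}^{4c}.$$

This proves the claim. By Lemma 2.2, $H$ and all the $K(B_e)$ are isomorphic to $K_v^\infty$. In particular,
$$H\cong\bigoplus_eK(B_e)^\infty.\tag{10}$$

### Step 5. Absorbing the edge algebras

Let $\mathcal S_e$ be the finite equivalence relation on $\widehat{\Gamma_v}\sqcup\widehat{\Gamma_w}$ of inducing the same character of $\Gamma_e$. These relations generate $\mathcal R$. Put
$$L_e=L^2(\mathcal S_e)\cong L^2(A1_e)\otimes_{B_e}L^2(A1_e),\qquad\Phi_e=\mathcal C(A,L_e^\infty).$$
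Then $\operatorname{Ind}_A^NL_e=K(B_e)$. By (7), (10) and Lemma 2.1(a)–(c),
$$M\cong_AN*_A\mathcal C\Big(A,\bigoplus_eL_e^\infty\Big)\cong_A\mathop{\ast}_{A}\,\big(Q_e^\circ*_A\Phi_e\big)_e .$$

By Lemma 2.1(c), (d) and (f),
$$\begin{aligned}\Phi_e&=A(1-1_e)\oplus B_e\,\bar\otimes\,\big(D_e*L(\mathbb F_\infty)\big),\\ Q_e^\circ*_A\Phi_e&=A(1-1_e)\oplus B_e\,\bar\otimes\,\big(P^\circ_e*L(\mathbb F_\infty)\big).\end{aligned}$$
Each $P_e^\circ$ is hyperfinite or an interpolated free group factor. By (F3), both free products on the right are isomorphic to $L(\mathbb F_\infty)$. Any two trace-preserving embeddings of $D_e$ in a II$_1$ factor are unitarily conjugate, so there is an isomorphism between them that fixes $D_e$. Thus $Q_e^\circ*_A\Phi_e\cong_A\Phi_e$, and
$$M\cong_AN_1,\qquad\text{where }N_1=\mathop{\ast}_{A}\,(\Phi_e)_e=\mathcal C\Big(A,\bigoplus_eL_e^\infty\Big).$$

### Step 6. From the generators to the whole relation

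Let $F=D_e*L(\mathbb F_\infty)$. Since $F$ is a factor and $D_e$ is finite-dimensional, $F\otimes D_e^{\rm op}$ acts normally and faithfully on $L^2(F)$. Hence $L^2(F)\otimes L^2(D_e)\ll L^2(F)$ as $F$-$D_e$-bimodules. Tensor with $L^2(B_e)$ and apply $L^2(N_1)\otimes_{\Phi_e}(\cdot)$. This gives
$$L^2(N_1)\otimes_AL_e\ll L^2(N_1)\qquad\text{as }N_1\text{-}A\text{-bimodules}.$$

By iteration, the same holds with $L_e$ replaced by any finite relative tensor product of the bimodules $L_e$. Since the $\mathcal S_e$ generate $\mathcal R$, the bimodule $L^2(\mathcal R)$ embeds in the direct sum of these tensor products. Therefore
$$\operatorname{Ind}_A^{N_1}L^2(\mathcal R)\ll\operatorname{Ind}_A^{N_1}L^2(A).$$
The reverse relation holds because $L^2(A)\subset L^2(\mathcal R)$. So the infinite multiples of these two bimodules are isomorphic. By Lemma 2.1(a) and (c), this gives the middle isomorphism in
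$$N_1\ \cong_A\ N_1*_A\mathcal C(A,L^2(A)^\infty)\ \cong_A\ N_1*_A\Phi(\mathcal R)\ \cong_A\ \Phi(\mathcal R).$$
The outer two follow from Lemma 2.1(b), because $L^2(A)\ll\bigoplus_eL_e\ll L^2(\mathcal R)$.

We have shown that $M_k(\mathbb C)\otimes L(\Gamma)\cong\Phi(\mathcal R)$. By Theorem C, $\Gamma$ is icc if and only if $\mathcal R$ is ergodic, which holds if and only if $\mathcal R_{\mathcal G}$ is ergodic. In that case Theorem C also gives
$$L(\Gamma)\cong\Phi(\mathcal R)^{1/k}\cong\Phi(\mathcal R)\cong\Phi(\mathcal R_{\mathcal G}).\qquad∎$$

## 5. Proofs of Theorems A and B and Corollary E

Let $\Gamma$ be a GBS group of rank $d$. Fix a vertex $v$, and let $\mathcal R_v$ be the restriction of $\mathcal R_{\mathcal G}$ to $\widehat{\Gamma_v}$. This set meets every class. Let $Z\le\Gamma_v$ be the kernel of the action on the Bass–Serre tree. The next lemma extends the computation made for $\mathrm{BS}(m,n)$ in [MV].

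**Lemma 5.1.**

* (a) *If $h(\Gamma)$ is amenable, then $\mathcal R_v$ is hyperfinite.*
* (b) *$\mathcal R_v$ contains the translations by a subgroup $T\le\widehat{\Gamma_v}$ whose closure contains $Z^\perp$.*

*Proof.* (a) If $x\sim y$, there is $g\in\Gamma$ with $y(\gamma)=x(g\gamma g^{-1})$ for all $\gamma$ in a finite index subgroup of $\Gamma_v$. Identifying $\widehat{\Gamma_v}$ with $[0,1)^d$, this gives $y\in h(g)^{\mathsf T}x+\mathbb Q^d$. So $\mathcal R_v$ is contained in a restriction of the orbit relation of the countable amenable group $\mathbb Q^d\rtimes h(\Gamma)^{\mathsf T}$ on $\mathbb R^d$. It is hyperfinite by [CFW].

(b) A *chain* along a path starting at $v$ is a sequence $(x_0,\dots,x_j)$ of characters of the successive vertex groups, with consecutive terms agreeing on the edge group. The chains along a fixed path form a group. Any character at any position extends to a chain.

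Let $T$ be generated by the initial terms $z$ of chains whose last term is trivial. Multiplying such a chain by a chain from $x$ to $y$ along the same path gives a chain from $xz$ to $y$. So $x\sim xz$ for all $x\in\widehat{\Gamma_v}$.

Suppose $g\in\Gamma_v$ is annihilated by $T$. We claim that $g$ can be transported through the edge groups along every path starting at $v$. Otherwise $g$ is transported along some path to an element $g_j$ lying outside the next edge group. Choose $x_j$ trivial on that edge group with $x_j(g_j)\ne1$. Put $x_{j+1}=1$ and extend backwards to a chain. Then $x_0\in T$ and $x_0(g)=x_j(g_j)\ne1$, a contradiction.

Since the vertex groups are abelian, the claim implies that $g$ fixes the whole tree. Thus $T^\perp\le Z$. ∎

The *associated flow* of a nonsingular relation on $X$ is the action of $\mathbb R$ on the invariant functions of its Maharam extension on $X\times\mathbb R$. It is an invariant of stable isomorphism. By Krieger's theorem [Kr], it is a complete isomorphism invariant for ergodic hyperfinite relations of type III.

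Moving along an edge with indices $(m,n)$ multiplies normalized Haar measure locally by $m/n$. Every point can be moved along every closed path at $v$, and every pair in $\mathcal R_v$ arises in this way. Translations preserve Haar measure. So by Lemma 5.1(b), every invariant function of the Maharam extension of $\mathcal R_v$ factors through $\widehat Z\times\mathbb R$.

**Proof of Theorem B.** In rank one the holonomy group is abelian. The action is also faithful, because $Z\neq 1$ would force $h(\Gamma)\subset\{\pm1\}$. So it suffices to prove the second statement.

We have $Z=1$, so $\mathcal R_v$ is ergodic and hyperfinite by Lemma 5.1. The invariant functions of its Maharam extension are exactly the $\log\Delta_\Gamma$-periodic functions on $\mathbb R$. The associated flow is therefore translation on $\mathbb R/\overline{\log\Delta_\Gamma}$. Since $\Delta_\Gamma\neq\{1\}$, the relation has type III. By Krieger's theorem, $\overline{\Delta_\Gamma}$ is a complete invariant of $\mathcal R_{\mathcal G}$ up to stable isomorphism. Now apply Theorems C and D. ∎

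**Proof of Theorem A.** Here $\Delta_\Gamma=|m/n|^{\mathbb Z}$, so statements 1 and 2 are equivalent by Theorem B. The integers $|m|/d$ and $|n|/d$ in (1) are coprime. So the set (1) determines, and is determined by, this unordered pair. This gives the equivalence of statements 2 and 3. The fundamental group is given by Theorems C and D. ∎

**Proof of Corollary E.** The group is an HNN extension of $\mathbb Z^d\times\mathbb Z$ with cyclic holonomy group and $Z=\mathbb Z^d$. Its dual relation is hyperfinite by Lemma 5.1.

Let $\hat S$ be the dual automorphism of $\mathbb T^d$. The invariant functions of the Maharam extension are the functions on $\mathbb T^d\times\mathbb R$ invariant under
$$(x,r)\mapsto(\hat S^{\pm1}x,\ r+\log(n/m)),$$
with a sign fixed by conventions. So the associated flow is the suspension of $\hat S^{\pm1}$ with constant roof $\log(n/m)$. Since $\hat S$ is mixing, the relation is ergodic of type III$_0$.

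The eigenvalues of the flow determine $\log(n/m)$. The ergodic components of its time-$\log(n/m)$ map then determine $\hat S$ up to measurable conjugacy. Conversely, these data determine the flow. Finally, $\hat S$ is Bernoulli [Ka], so it is classified by its entropy [Or], which equals that of $S$. Apply Krieger's theorem and Theorems C and D. ∎

## 6. The remaining groups of rank one

The amenable GBS groups of rank one are $\mathbb Z$ and the groups $\mathrm{BS}(1,n)$. Their algebras are classical:

* $L^\infty[0,1]$ for $\mathbb Z$ and $\mathrm{BS}(1,1)$;
* $M_2(L^\infty[0,1])$ for $\mathrm{BS}(1,-1)$;
* $R$ for $\mathrm{BS}(1,n)$ with $|n|\ge2$, by Connes' theorem.

Only the nonamenable unimodular groups remain.

**Proposition 6.1.** *Let $\Gamma$ be a nonamenable unimodular GBS group of rank one. Then $L(\Gamma)$ has diffuse centre, and almost every factor in its central decomposition is an interpolated free group factor.*

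*Proof.* Remove the loops as in Step 1 of Section 4. Formulas (4) and (5) remain valid. Since $h(\Gamma)\subset\{\pm1\}$, there is an infinite cyclic normal subgroup $\langle z\rangle$ contained in all edge groups. The algebra $C=W^*(z+z^{-1})\subset A$ is diffuse and central in $M$.

Over $C$, the fibres of $A$ are finite-dimensional. The fibres of $Q_e$ are finite direct sums of copies of $\mathbb C$ and $P_e$. The class of finite direct sums of hyperfinite algebras and interpolated free group factors is closed under amalgamated free products over finite-dimensional subalgebras [DR]. So almost every fibre of $M$ belongs to this class.

Since $\Gamma$ is nonamenable, $M$ has no hyperfinite direct summand. This proves the statement for $M$, and it passes to the corner $L(\Gamma)$. ∎

According to the preprint [OAI], all interpolated free group factors are isomorphic. Granting this, (F4) shows that $L(\Gamma)\cong L^\infty[0,1]\,\bar\otimes\,L(\mathbb F_2)$ for every group in Proposition 6.1. Together with Theorem B, this classifies the von Neumann algebras of all GBS groups of rank one, and in particular of all Baumslag–Solitar groups.
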